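\documentclass[authoryear,preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}

\begin{document}

\begin{frontmatter}

\title{Sharp Tree Diagram Bounds for Ursell Functions of All Orders in
Ferromagnetic Ising Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Ursell function is the joint cumulant of several spins. For
ferromagnetic Ising models in zero field, Aizenman's tree diagram bound
of 1982 controls the Ursell function of four spins in terms of pair
correlations. We extend this bound to all orders: on every finite graph
and at every temperature, the Ursell function of $2k$ spins is at most
$2^{k-1}$ times the sum of all quartic tree diagrams in absolute value.
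The constant is optimal for every $k$.

Two applications are given. First, the partition function has no zeros
at complex fields of modulus less than $\frac23\chi^{-3/2}$, where
$\chi$ is the susceptibility, and the constant $\frac23$ is optimal.
Second, every connected correlation of a lattice $\phi^4$ field is
bounded by the lowest order of its skeleton expansion, at any coupling
strength.

The argument compares power series in an imaginary field. It includes
short proofs that Ursell functions alternate in sign and that their
absolute values increase with the couplings.
\end{abstract}

\end{frontmatter}

\section{Introduction}

For many systems of dependent variables, much is known about pair
correlations, whereas the questions of interest involve many variables
at once. The part of their dependence which is not explained by smaller
groups is measured by their joint cumulant, called an Ursell function in
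statistical mechanics. One would thus like to bound the Ursell functions
$u_{2k}$ of all orders in terms of $u_2$ alone.

We consider the Ising model with ferromagnetic pair interactions and no
external field. Here the signs are known. The inequality $u_4\leq0$ is
due to \citet{Lebowitz1974}, for $u_6\geq0$ see \citet{Percus1975} and
\citet{Sylvester1975}, and \citet{Shlosman1986} proved
$(-1)^{k-1}u_{2k}\geq0$ for all $k$. As to the size,
\citet{Aizenman1982} obtained the tree diagram bound
\begin{align}
\label{eq:four}
|u_4(x_1,x_2,x_3,x_4)|\leq 2\sum_v u_2(x_1,v)\,u_2(x_2,v)\,u_2(x_3,v)\,u_2(x_4,v).
\end{align}
It underlies his proof that critical scaling limits are Gaussian above
four dimensions \citep[for dimension four, see][]{ADC2021}. For
percolation, the analogous bound by trees holds for any number of points
\citep{AN1984}. However, Ursell functions are alternating sums and not
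probabilities, and to our knowledge the extension of (\ref{eq:four}) to
six or more spins has remained open.

Several weaker substitutes are in use. Tree-like decay of cumulants has
been derived from analyticity or cluster expansions
\citep{DIS1974,DousseFeray2019}, with constants which are not expressed
through pair correlations. \citet{Newman1975} bounded the higher
cumulants of a nonnegative linear combination of spins by powers of its
fourth cumulant, but these bounds grow faster than the volume. For
$\phi^4$ fields, skeleton inequalities \citep{BFS1983,BovierFelder1984}
bound $u_4$ and the untruncated correlations by diagrams in the full
two-point function.

A related statement is that $|u_{2k}|$ increases with each coupling. It
is due to \citet{CJN2023}. Recently, \citet{BCS2026} reported a
counterexample to an auxiliary inequality in its proof, though not to
the statement itself. We need this monotonicity and prove it by a
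different argument.

We treat all orders at once by continuing random current identities to
imaginary fields, where their terms have Taylor coefficients of one
sign. Our goals are a) to extend (\ref{eq:four}) to all orders with the
optimal constant, b) to determine the largest zero-free disc of the form
$|h|<C\chi^{-3/2}$ which is valid for all ferromagnets, and c) to bound
all connected correlations of $\phi^4$ fields by their leading skeleton
diagrams.

\section{Ursell Functions and Tree Diagrams}

\subsection{The Ising Model}

Let $V$ be a finite set of sites and let $J_{xy}=J_{yx}\geq0$ be
couplings between distinct sites. We call $(V,J)$ a model. For
$h\in\mathbb{C}^V$ its partition function is
\begin{align*}
Z(h)=2^{-|V|}\sum_{\sigma\in\{-1,1\}^V}
\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\sum_x h_x\sigma_x\Big).
\end{align*}
Where $Z(h)\neq0$, we write $\langle\cdot\rangle_h$ for the corresponding
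normalized average. For sites $x_1,\ldots,x_n$, which need not be
distinct, the Ursell function is
\begin{align*}
u_n(x_1,\ldots,x_n)=
\frac{\partial^n\log Z}{\partial h_{x_1}\cdots\partial h_{x_n}}(0).
\end{align*}
It vanishes for odd $n$, and
$g(x,y):=u_2(x,y)=\langle\sigma_x\sigma_y\rangle_0$.

\subsection{Bounding Ursell Functions by Quartic Trees}

Let $\mathcal{T}_k$ be the set of trees with $2k$ leaves, labeled
$1,\ldots,2k$, whose inner vertices are unlabeled and have degree four.
Such a tree has $k-1$ inner vertices and $3k-2$ edges. The count of
labeled trees with prescribed degrees, divided by the $(k-1)!$ labelings
of the inner vertices, gives
\begin{align}
\label{eq:count}
|\mathcal{T}_k|=\frac{(3k-3)!}{(k-1)!\,6^{k-1}}.
\end{align}
The sum of all tree diagrams is
\begin{align*}
D(x_1,\ldots,x_{2k})=\sum_{T\in\mathcal{T}_k}\ \sum_{\psi}\
\prod_{\{a,b\}\in E(T)}g(\psi(a),\psi(b)),
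\end{align*}
where $\psi$ runs over all maps from the vertices of $T$ to $V$ which
send leaf $j$ to $x_j$ for every $j$. In particular,
$D(x_1,x_2)=g(x_1,x_2)$.

\begin{theorem}
\label{thm:tree}
For every model, every $k\geq1$, and all $x_1,\ldots,x_{2k}\in V$,
\begin{align}
\label{eq:tree}
0\leq(-1)^{k-1}u_{2k}(x_1,\ldots,x_{2k})\leq 2^{k-1}D(x_1,\ldots,x_{2k}).
\end{align}
For no $k$ can $2^{k-1}$ be replaced by a smaller constant.
\end{theorem}

Section~\ref{sec:proofs} contains the proof. The left inequality is
Shlosman's theorem, and for $k=2$ the right one is (\ref{eq:four}). The
first new case is
\begin{align*}
u_6(x_1,\ldots,x_6)\leq4\sum_{\{I,I'\}}\sum_{v,w\in V}
g(v,w)\prod_{j\in I}g(x_j,v)\prod_{j\in I'}g(x_j,w),
\end{align*}
with a sum over the ten partitions of $\{1,\ldots,6\}$ into two triples.

\subsection{Comparing Power Series in an Imaginary Field}

Put $h=\ii\theta$ and $\partial_x=\partial/\partial\theta_x$. For
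$\theta$ near $0$ define
\begin{align*}
F(\theta)=-\log\frac{Z(\ii\theta)}{Z(0)},\qquad
m_x=\partial_xF,\qquad G_{xy}=\partial_x\partial_yF,\qquad
R_{xy}=\langle\sigma_x\sigma_y\rangle_{\ii\theta}.
\end{align*}
The function $F$ is even, and
\begin{align}
\label{eq:coeff}
\partial_{x_1}\cdots\partial_{x_{2k}}F(0)=(-1)^{k-1}u_{2k}(x_1,\ldots,x_{2k}).
\end{align}
Direct differentiation shows
\begin{align}
\label{eq:basic}
\langle\sigma_x\rangle_{\ii\theta}=\ii m_x,\qquad
G_{xy}=R_{xy}+m_xm_y,\qquad
\frac{\partial F}{\partial J_{yz}}=R_{yz}(0)-R_{yz}.
\end{align}
For example, a single spin has $F=-\log\cos\theta$, $m=\tan\theta$, and
$G=1+m^2$.

We write $f\preceq f'$ if all Taylor coefficients of $f'-f$ at
$\theta=0$ are nonnegative. This relation is preserved by sums, by
partial derivatives, and by multiplication with a series $\succeq0$.
Also, $f\succeq0$ implies $e^f\succeq1$.

\begin{theorem}
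\label{thm:series}
In every model the following hold.
\begin{enumerate}
\item[(a)] $F\succeq0$, and $\partial F/\partial J_{yz}\succeq0$ for all
$y\neq z$.
\item[(b)] For all $x,y,z\in V$,
\begin{align*}
\partial_x\partial_y\partial_zF\ \preceq\ 2\sum_{v\in V}G_{vx}\,G_{vy}\,G_{vz}\,m_v .
\end{align*}
\end{enumerate}
\end{theorem}

By (\ref{eq:coeff}), part (a) consists of the statements of
\citet{Shlosman1986} and \citet{CJN2023}. Neither paper is used in our
proof, which is also deferred to Section~\ref{sec:proofs}. Part (b) is
the new inequality. Its terms of degree one are (\ref{eq:four}), and its
higher terms bound each Ursell function by those of lower order.

\section{Random Currents, Switching, and Clusters}

The tools of this section are classical. Random currents and switching
go back to \citet{GHS1970} and \citet{Aizenman1982}, and conditioning on
a cluster is used as in \citet{AG1983} and \citet{AF1986}. We derive the
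forms which we need.

\subsection{Random Currents}

Let $h_x>0$ for all $x$. Add a ghost site $\gh$ with couplings
$J_{x\gh}=h_x$. A current $\mathbf{n}$ assigns a nonnegative integer
$\mathbf{n}_e$ to each pair $e$ of distinct sites in $V\cup\{\gh\}$. We
view it as a multigraph and give it the weight
$w(\mathbf{n})=\prod_eJ_e^{\mathbf{n}_e}/\mathbf{n}_e!$. Its set of
sources $\partial\mathbf{n}$ consists of the sites in $V$ of odd degree.
Expanding the exponential and summing over the spins yields, for
$A\subseteq V$,
\begin{align}
\label{eq:current}
\sum_{\partial\mathbf{n}=A}w(\mathbf{n})=Z(h)\,\langle\sigma_A\rangle_h,
\qquad\sigma_A=\prod_{x\in A}\sigma_x .
\end{align}
For an event $E$ which depends only on $\mathbf{n}_1+\mathbf{n}_2$, set
\begin{align*}
[A,B;E]=Z(h)^{-2}\sum_{\partial\mathbf{n}_1=A,\ \partial\mathbf{n}_2=B}
w(\mathbf{n}_1)\,w(\mathbf{n}_2)\,I_E,
\end{align*}
where $I$ is the indicator. If there is no restriction, we write
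$[A,B]$, which equals
$\langle\sigma_A\rangle_h\langle\sigma_B\rangle_h$. Sources are listed
modulo two, so that $xy$ stands for the symmetric difference
$\{x\}\triangle\{y\}$. The event that $x$ and $y$ are connected in
$\mathbf{n}_1+\mathbf{n}_2$ is denoted by $x\conn y$. Note that a current
with sources $xy$ connects $x$ to $y$, and a current with the single
source $x$ connects $x$ to $\gh$.

\subsection{Switching}

For $x,y\in V\cup\{\gh\}$ and $P=(\{x\}\triangle\{y\})\cap V$ we have
\begin{align}
\label{eq:switch}
[A,B;\,E,\ x\conn y]=[A\triangle P,\,B\triangle P;\,E,\ x\conn y].
\end{align}
To see this, fix $\mathbf{n}=\mathbf{n}_1+\mathbf{n}_2$. The ratio
$w(\mathbf{n}_1)w(\mathbf{n}_2)/w(\mathbf{n})$ is the number of edge
subsets of the multigraph $\mathbf{n}$ with multiplicities
$\mathbf{n}_1$. Taking the symmetric difference with a fixed path from
$x$ to $y$ is a bijection on edge subsets. It changes the sources of a
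subset, and those of its complement, by $P$.

\subsection{Conditioning on a Cluster}

For $S\subseteq V$, an upper index $S$ refers to the model on
$V\setminus S$ with the inherited couplings. Thus $Z^V=1$, and
$m_x^S=\partial_xF^S$ vanishes if $x\in S$. For $x,y\in S$ let
$c_S(x,y)\geq0$ be the sum of $w(\mathbf{n}_1)w(\mathbf{n}_2)$ over all
currents on the pairs inside $S$ such that $\partial\mathbf{n}_1=xy$,
$\partial\mathbf{n}_2=\emptyset$, and $\mathbf{n}_1+\mathbf{n}_2$
connects all sites of $S$. If $x$ or $y$ is not in $S$, let
$c_S(x,y)=0$. These numbers do not depend on the field. Define
\begin{align}
\label{eq:p}
p_S(x,y)=c_S(x,y)\Big(\frac{Z^S(\ii\theta)}{Z(\ii\theta)}\Big)^2
=p_S^0(x,y)\,e^{2(F-F^S)},
\end{align}
where $p_S^0(x,y)\geq0$ is the value at $\theta=0$.

\begin{lemma}
\label{lem:cluster}
For $\theta$ near $0$ and all $v,x,y,z\in V$, with $y\neq z$ in
(\ref{eq:L2}),
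\begin{align}
G_{xy}&=\sum_S p_S(x,y),\label{eq:L1}\\
-\partial_xR_{yz}&=\sum_S\big(p_S(x,y)\,m_z^S+p_S(x,z)\,m_y^S\big),\label{eq:L2}\\
\sum_{S\ni v}p_S(x,y)&=R_{vx}R_{vy}+m_xm_y-\sum_Sp_S(v,v)\,m_x^Sm_y^S.\label{eq:L3}
\end{align}
\end{lemma}

\begin{proof}
We first work with positive $h$. Write $M_x=\langle\sigma_x\rangle_h$,
define $M_x^S$ likewise with $M_x^S=0$ for $x\in S$, and read $R$ and
$p_S$ with $h$ in place of $\ii\theta$.

If a site is not connected to $\gh$, its component in
$\mathbf{n}_1+\mathbf{n}_2$ is a set $S\subseteq V$. Both currents then
vanish on all pairs with exactly one site in $S$, including the pairs
with $\gh$, and each current has an even number of sources in $S$. For
fixed $S$ the sum over the currents therefore factorizes into a sum
inside $S$ and two unrestricted sums outside $S$. The latter are given
by (\ref{eq:current}) for the model on $V\setminus S$.

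By (\ref{eq:switch}), $M_yM_x=[y,x]=[xy,\emptyset;x\conn\gh]$. Summing
over the component of $x$, we obtain
\begin{align*}
R_{xy}-M_xM_y=[xy,\emptyset;x\nconn\gh]=\sum_Sp_S(x,y).
\end{align*}
In the same way $R_{yz}M_x=[xyz,\emptyset;x\conn\gh]$, and hence
\begin{align*}
\frac{\partial R_{yz}}{\partial h_x}=[xyz,\emptyset;x\nconn\gh]
=\sum_S\big(p_S(x,y)M_z^S+p_S(x,z)M_y^S\big),
\end{align*}
because by parity the component of $x$ contains exactly one of $y$ and
$z$. Finally, we switch first between $v$ and $x$ and then between $v$
and $\gh$:
\begin{align*}
\sum_{S\ni v}p_S(x,y)&=[xy,\emptyset;\,v\conn x,\ v\nconn\gh]
=[vy,vx;\,v\nconn\gh]\\
&=R_{vy}R_{vx}-[y,x;\,v\conn\gh]\\
&=R_{vx}R_{vy}-M_xM_y+[y,x;\,v\nconn\gh]\\
&=R_{vx}R_{vy}-M_xM_y+\sum_Sp_S(v,v)M_x^SM_y^S .
\end{align*}
After multiplication by $Z(h)^2$, all three identities relate entire
functions of $h$. They thus remain valid at $h=\ii\theta$, where
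$M=\ii m$, $M^S=\ii m^S$, and $\partial_x=\ii\,\partial/\partial h_x$.
This gives (\ref{eq:L1})--(\ref{eq:L3}).
\end{proof}

\section{Zeros of the Partition Function}

\subsection{The Role of the First Zero}

In a uniform field, all zeros of $Z$ are purely imaginary
\citep{LeeYang1952}. The modulus of the first zero is the radius of
convergence of the cumulant series. For the nearest-neighbor model on
$\mathbb{Z}^d$ it stays positive in the infinite-volume limit at all
temperatures above the critical one \citep{Ott2020,JiangNewman2024}, and
\citet{BCS2026} compare it with the mass gap in the plane. We ask what
can be said on an arbitrary graph if only the susceptibility
\begin{align*}
\chi=\max_{x\in V}\sum_{y\in V}g(x,y)
\end{align*}
is known.

\subsection{Findings}

\begin{corollary}
\label{cor:zeros}
In every model, for all $k\geq1$ and $x_1\in V$,
\begin{align}
\label{eq:summed}
\sum_{x_2,\ldots,x_{2k}\in V}|u_{2k}(x_1,\ldots,x_{2k})|
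\leq\frac{(3k-3)!}{(k-1)!\,3^{k-1}}\,\chi^{3k-2}.
\end{align}
Moreover, $Z(h)\neq0$ for all $h\in\mathbb{C}^V$ with
$\max_x|h_x|<\frac23\chi^{-3/2}$. The constant $\frac23$ cannot be
increased, even for uniform fields.
\end{corollary}

Neither bound involves the number of sites, their degrees, or the range
of the interaction. The constant $\frac23$ is approached by the
Curie--Weiss model near its critical point.

\section{Connected Correlations of Lattice $\phi^4$ Fields}

\subsection{The Model}

For $\lambda>0$, $a\in\mathbb{R}$, and $J_{xy}\geq0$, the lattice
$\phi^4$ field is the random vector in $\mathbb{R}^V$ with density
proportional to
\begin{align*}
\exp\Big(\sum_{\{x,y\}}J_{xy}\phi_x\phi_y
-\sum_x\Big(\frac{\lambda}{24}\phi_x^4+\frac a2\phi_x^2\Big)\Big).
\end{align*}
Let $u^\phi_{2k}$ denote its joint cumulants, and let $D^\phi$ be the sum
of tree diagrams formed with the full two-point function
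$g^\phi(x,y)=\mathbb{E}[\phi_x\phi_y]$. The lowest order of the skeleton
expansion of $u_{2k}^\phi$ is $(-\lambda)^{k-1}D^\phi$.

\subsection{Findings}

\begin{corollary}
\label{cor:phi}
For all $k\geq1$ and $x_1,\ldots,x_{2k}\in V$,
\begin{align*}
0\leq(-1)^{k-1}u^\phi_{2k}(x_1,\ldots,x_{2k})
\leq\lambda^{k-1}D^\phi(x_1,\ldots,x_{2k}).
\end{align*}
\end{corollary}

For $k=2$ this is the first skeleton inequality of \citet{BFS1983}. The
optimal constant in Theorem~\ref{thm:tree} is needed here: it is what
makes the weight of each vertex exactly $\lambda$.

\section{Conclusion}

In a ferromagnetic Ising model without field, pair correlations bound
the Ursell functions of all orders through quartic trees, with a factor
of $2$ for each vertex. No assumption on the graph or the temperature is
required, and the factor cannot be lowered.

The bound is optimal as a statement about all graphs. On a given
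lattice of low dimension it may be far from an equality near the
critical point, as is already the case for (\ref{eq:four}). Also, our
argument relies on the fact that the weights $c_S$ do not depend on the
field. We do not have a substitute for this property for spins with
several components, and we make no claim about such models.

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:series}(a)}

The induction is in the spirit of the proofs of alternating signs for
repulsive lattice gases, which also pass through ratios of partition
functions \citep[see][]{ScottSokal2005}. Write $f\succeq_d0$ if the
Taylor coefficients of $f$ of total degree at most $d$ are nonnegative.
This property is preserved by sums, products, and exponentials. We prove
for all $d\geq0$:
\begin{align*}
\partial F/\partial J_{yz}\succeq_d0\quad
\mbox{in every model and for all }y\neq z.\tag{H$_d$}
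\end{align*}
Since $F(0)=0$ for all couplings, (H$_0$) holds.

Assume (H$_d$). Given $S\subseteq V$, let $J'$ arise from $J$ by setting
all couplings which involve a site of $S$ to zero. Then
$F_{J'}=F^S-\sum_{x\in S}\log\cos\theta_x$, so that
\begin{align}
\label{eq:delete}
F-F^S=(F_J-F_{J'})+\sum_{x\in S}(-\log\cos\theta_x).
\end{align}
The Taylor coefficients of $F$ are smooth functions of the couplings.
Integrating (H$_d$) along the segment from $J'$ to $J$ gives
$F_J-F_{J'}\succeq_d0$. Furthermore, $-\log\cos\theta_x\succeq0$, as its
derivative is $\tan\theta_x$. Hence $F-F^S\succeq_d0$, and
$p_S(x,y)\succeq_d0$ by (\ref{eq:p}).

By (\ref{eq:L1}), $\partial_ym_x=G_{xy}\succeq_d0$ for all $x,y$. As
$m_x(0)=0$, we obtain $m_x\succeq_{d+1}0$. This holds in every model and
thus also for $m_x^S$. Now (\ref{eq:basic}) and (\ref{eq:L2}) show
\begin{align*}
\partial_x\frac{\partial F}{\partial J_{yz}}
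=\sum_S\big(p_S(x,y)\,m_z^S+p_S(x,z)\,m_y^S\big)\succeq_d0
\end{align*}
for all $x$. Since $\partial F/\partial J_{yz}$ vanishes at $\theta=0$,
this is (H$_{d+1}$).

Consequently $\partial F/\partial J_{yz}\succeq0$, and (\ref{eq:delete})
gives $F\succeq F^S$. The choice $S=V$ yields $F\succeq0$. \qed

\subsection{Proof of Theorem~\ref{thm:series}(b)}

Applying the inequality $F\succeq F^S$ also to the models on subsets of
$V$, we have
\begin{align}
\label{eq:mono}
F\succeq F^S\succeq F^{S'}\succeq0\qquad\mbox{for }S\subseteq S'\subseteq V.
\end{align}
Put $\delta_z^S=m_z-m_z^S$. By (\ref{eq:mono}) and (\ref{eq:p}),
\begin{align}
\label{eq:order}
\delta_z^{S'}\succeq\delta_z^S\succeq0\quad\mbox{for }S\subseteq S',
\qquad p_S(x,y)\succeq p_S^0(x,y)\geq0.
\end{align}
Also by (\ref{eq:p}), $\partial_zp_S(x,y)=2p_S(x,y)\,\delta_z^S$.
Differentiation of (\ref{eq:L1}) therefore gives
\begin{align}
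\label{eq:third}
\partial_x\partial_y\partial_zF=2\sum_Sp_S(x,y)\,\delta_z^S .
\end{align}
Since $R_{vv}=1$, we have $G_{vv}=1+m_v^2$. The cases $x=y=v$ of
(\ref{eq:L1}) and (\ref{eq:third}) thus read
\begin{align}
\label{eq:moments}
\sum_Sp_S(v,v)=1+m_v^2,\qquad
\sum_Sp_S(v,v)\,\delta_z^S=m_vG_{vz}.
\end{align}
We bound the two factors in (\ref{eq:third}) in turn.

\medskip
\noindent\emph{Step 1: the effect of deleting sites.} We claim that
\begin{align}
\label{eq:step1}
\delta_z^S\preceq\sum_{v\in S}m_vG_{vz}.
\end{align}
Only sets which contain $v$ contribute to (\ref{eq:moments}), and the
first identity at $\theta=0$ says that $\sum_Sp_S^0(v,v)=1$. With
(\ref{eq:order}), the second identity gives
\begin{align*}
m_vG_{vz}\succeq\sum_Sp_S^0(v,v)\,\delta_z^{\{v\}}=\delta_z^{\{v\}}.
\end{align*}
This is the claim for a single site. For $S=\{v_1,\ldots,v_r\}$ let
$S_j=\{v_1,\ldots,v_j\}$ and $S_0=\emptyset$. The single-site bound in
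the model on $V\setminus S_{j-1}$, followed by (\ref{eq:mono}), shows
\begin{align*}
m_z^{S_{j-1}}-m_z^{S_j}\preceq m_{v_j}^{S_{j-1}}\,G_{v_jz}^{S_{j-1}}
\preceq m_{v_j}G_{v_jz}.
\end{align*}
If $z\in S_{j-1}$, the first two expressions vanish and the same chain
holds. Summation over $j$ proves (\ref{eq:step1}).

\medskip
\noindent\emph{Step 2: clusters through a given site.} We claim that
\begin{align}
\label{eq:step2}
\sum_{S\ni v}p_S(x,y)
=G_{vx}G_{vy}-\sum_Sp_S(v,v)\,\delta_x^S\delta_y^S
\preceq G_{vx}G_{vy}.
\end{align}
Abbreviate $K=m_v^2m_xm_y-m_v(m_xG_{vy}+m_yG_{vx})$. Inserting
$m^S=m-\delta^S$ and using (\ref{eq:moments}), we find
\begin{align*}
\sum_Sp_S(v,v)\,m_x^Sm_y^S=m_xm_y+K+\sum_Sp_S(v,v)\,\delta_x^S\delta_y^S .
\end{align*}
On the other hand, by (\ref{eq:basic}),
\begin{align*}
R_{vx}R_{vy}=(G_{vx}-m_vm_x)(G_{vy}-m_vm_y)=G_{vx}G_{vy}+K .
\end{align*}
Substituting both expressions into (\ref{eq:L3}) gives the identity in
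(\ref{eq:step2}). The subtracted sum is $\succeq0$ by (\ref{eq:order}).

\medskip
\noindent\emph{Step 3: combination.} All factors below are $\succeq0$.
Hence (\ref{eq:third}), (\ref{eq:step1}), and (\ref{eq:step2}) imply
\begin{align*}
\partial_x\partial_y\partial_zF
\preceq2\sum_{v\in V}m_vG_{vz}\sum_{S\ni v}p_S(x,y)
\preceq2\sum_{v\in V}m_vG_{vz}G_{vx}G_{vy},
\end{align*}
as asserted. \qed

\subsection{Proof of Theorem~\ref{thm:tree}}

\noindent\emph{The inequalities.} For a list of sites, let $U$ denote
the corresponding partial derivative of $F$ at $0$. By
Theorem~\ref{thm:series}(a) we have $U\geq0$, and $U$ vanishes on lists
of odd length. In view of (\ref{eq:coeff}) it remains to show that
$U\leq2^{k-1}D$ on lists of length $2k$. For $k=1$ this is an equality.

Let $k\geq2$. We apply $\partial_{x_4}\cdots\partial_{x_{2k}}$ to
Theorem~\ref{thm:series}(b) with $(x,y,z)=(x_1,x_2,x_3)$ and set
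$\theta=0$. The product rule gives
\begin{align}
\label{eq:rec}
U(x_1,\ldots,x_{2k})\leq2\sum_{v\in V}\ \sum_{(I_1,\ldots,I_4)}\
\prod_{r=1}^4U(v,x_{I_r}).
\end{align}
Here $x_I=(x_j)_{j\in I}$, and the inner sum runs over the partitions of
$\{1,\ldots,2k\}$ into four sets of odd size with $1\in I_1$, $2\in I_2$,
and $3\in I_3$.

In a tree $T\in\mathcal{T}_k$, the paths between the leaves $1$, $2$,
and $3$ meet in a unique inner vertex. Cutting $T$ there produces four
quartic trees, each of which has the cut vertex as an additional leaf.
Their other leaves form a partition as above. Conversely, any such
partition and any four such trees determine $T$. Therefore
\begin{align}
\label{eq:recD}
D(x_1,\ldots,x_{2k})=\sum_{v\in V}\ \sum_{(I_1,\ldots,I_4)}\
\prod_{r=1}^4D(v,x_{I_r}).
\end{align}
Write $|I_r|+1=2k_r$. Then $k_r\geq1$ and $\sum_r(k_r-1)=k-2$, so each
$k_r$ is less than $k$. By induction, the product in (\ref{eq:rec}) is
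at most $2^{k-2}$ times the product in (\ref{eq:recD}). This proves
(\ref{eq:tree}).

\medskip
\noindent\emph{Optimality.} Fix $T_0\in\mathcal{T}_k$. Let $V$ be its
vertex set and $x_j$ its leaf $j$. Let $\tanh J_e=\varepsilon_e$ on the
edges of $T_0$, and let all other couplings vanish.

Removing an edge $e=\{y,z\}$ splits the model into two parts with
partition functions $Z'$ and $Z''$. Up to a term which does not depend
on $h$,
\begin{align*}
\log Z=\log Z'+\log Z''+\log\Big(1+\varepsilon_e\,
\frac{\partial\log Z'}{\partial h_y}\,\frac{\partial\log Z''}{\partial h_z}\Big).
\end{align*}
Both parts contain a leaf of $T_0$. Thus $u_{2k}(x_1,\ldots,x_{2k})$
vanishes if $\varepsilon_e=0$, and as a power series in the
$\varepsilon_e$ it is divisible by $\prod_e\varepsilon_e$. The displayed
formula holds on any tree. By induction on the number of edges, it shows
that the coefficient of $\prod_e\varepsilon_e$ in $\log Z$ is
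$\prod_v\ell^{(\deg v)}(h_v)$ up to an additive constant, where
$\ell=\log\cosh$. We differentiate once at each leaf and use
$\ell''(0)=1$ and $\ell^{(4)}(0)=-2$. If all $\varepsilon_e$ equal
$\varepsilon$, this gives
\begin{align*}
u_{2k}(x_1,\ldots,x_{2k})=(-2)^{k-1}\varepsilon^{3k-2}(1+O(\varepsilon)).
\end{align*}

In this model $g(x,y)=\varepsilon^{\mathrm{dist}(x,y)}$. A pair
$(T,\psi)$ therefore contributes $\varepsilon^L$ to $D$, where $L$ is the
total length of the paths in $T_0$ from $\psi(a)$ to $\psi(b)$ for
$\{a,b\}\in E(T)$. Every edge of $T_0$ separates two leaves and must lie
on one of these paths, so $L\geq3k-2$. In case of equality, every edge
of $T_0$ lies on the path of exactly one edge of $T$, and these two
edges split the leaves in the same way. Distinct edges of $T_0$ induce
distinct splits, and both trees have $3k-2$ edges. They thus have the
same splits, which means that $T=T_0$. Each edge is then mapped onto
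itself, so $\psi$ is the identity. Hence
$D=\varepsilon^{3k-2}(1+O(\varepsilon))$, and $|u_{2k}|/D\to2^{k-1}$ as
$\varepsilon\to0$. \qed

\subsection{Proof of Corollary~\ref{cor:zeros}}

Root a tree diagram at leaf $1$ and sum over the positions of all other
vertices, beginning with those farthest from the root. Each edge
contributes at most $\chi$. With (\ref{eq:count}) and (\ref{eq:tree}),
this gives (\ref{eq:summed}). For $\max_x|h_x|\leq r$, the Taylor series
of $\log(Z(h)/Z(0))$ is thus dominated by
\begin{align*}
|V|\sum_{k\geq1}\frac{(3k-3)!}{(2k)!\,(k-1)!\,3^{k-1}}\,\chi^{3k-2}r^{2k}.
\end{align*}
The ratio of consecutive terms tends to $\frac94\chi^3r^2$. If
$r<\frac23\chi^{-3/2}$, the series converges, its exponential equals
$Z(h)/Z(0)$ by the identity theorem, and so $Z(h)\neq0$.

Now suppose that the assertion holds for uniform fields with a constant
$C$ in place of $\frac23$. Consider $N$ sites with $J_{xy}=\beta/N$ and
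$0<\beta<1$. We use two classical facts about this Curie--Weiss model
\citep[see e.g.][]{Ellis1985}. As $N\to\infty$, the susceptibility tends
to $1/(1-\beta)$. For real uniform $h$, the function
$f_N(h)=N^{-1}\log(Z(h)/Z(0))$ tends to a limit whose derivative $M$
solves $M=\tanh(\beta M+h)$.

Let $r<C(1-\beta)^{3/2}$. For large $N$, the $f_N$ are holomorphic in
$|h|<r$, with $f_N(0)=0$ and $\mathrm{Re}\,f_N\leq r$. By the
Borel--Carath\'eodory inequality and Vitali's theorem, $M$ extends
holomorphically to this disc. The function $m(\theta)=-\ii M(\ii\theta)$
is real on $(-r,r)$ and satisfies
\begin{align*}
\theta=\arctan m-\beta m,
\end{align*}
first near $0$ and then on the whole interval by analyticity.
Differentiation gives $1=m'\,((1+m^2)^{-1}-\beta)$, so $|m|$ never
reaches $m_*=\sqrt{(1-\beta)/\beta}$. As $\arctan m-\beta m$ increases
on $[-m_*,m_*]$, it follows that
\begin{align*}
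r\leq\arctan m_*-\beta m_*=\Big(\frac23+o(1)\Big)(1-\beta)^{3/2}
\qquad(\beta\uparrow1).
\end{align*}
Hence $C\leq\frac23$. \qed

\subsection{Proof of Corollary~\ref{cor:phi}}

We use the approximation theorem of \citet{SimonGriffiths1973} in the
following form. Replace each site $x$ by a block of $N$ spins
$\sigma_{x,s}$, put $b=(2/\lambda)^{1/4}N^{-3/4}$ and
$\phi_x^N=b\sum_s\sigma_{x,s}$, and give the spins the weight
\begin{align*}
\exp\Big(\sum_{\{x,y\}}J_{xy}\phi_x^N\phi_y^N
+\sum_x\Big(\frac1{2N}\Big(\sum_s\sigma_{x,s}\Big)^2-\frac a2(\phi_x^N)^2\Big)\Big).
\end{align*}
For large $N$ this is a ferromagnetic Ising model, and all joint moments
of $\phi^N$ converge to those of $\phi$ as $N\to\infty$.

Since cumulants are multilinear, the signs follow from
Theorem~\ref{thm:tree}. The upper bound is an equality for $k=1$, so let
$k\geq2$ and write $g^N(x,y)=\langle\phi_x^N\phi_y^N\rangle_0$. The spins
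of a block are exchangeable, and no correlation exceeds one. Therefore
\begin{align*}
b\sum_s\langle\sigma_{x,s}\sigma_{y,t}\rangle_0=\frac{g^N(x,y)}{bN},\qquad
\langle\sigma_{x,s}\sigma_{y,t}\rangle_0
\leq\frac{g^N(x,y)}{(bN)^2}+I_{\{(x,s)=(y,t)\}}.
\end{align*}
Sum (\ref{eq:tree}) over the spins in the blocks $x_1,\ldots,x_{2k}$ and
multiply by $b^{2k}$. Apply the first relation to the $2k$ edges at the
leaves and the second to the $k-2$ inner edges, and expand the product.

Consider a term in which the indicator is chosen on $j$ inner edges. It
has $k-1-j$ free indices within blocks. It is thus a sum over blocks of
products of $g^N$, which is bounded in $N$, multiplied by
\begin{align*}
2^{k-1}\,N^{k-1-j}\,(bN)^{-2k-2(k-2-j)}
=\Big(\frac{2}{b^4N^3}\Big)^{k-1}(b^2N)^j=\lambda^{k-1}(b^2N)^j .
\end{align*}
Since $b^2N\to0$, only the terms with $j=0$ remain in the limit. Their
sum tends to $\lambda^{k-1}D^\phi(x_1,\ldots,x_{2k})$. \qed

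\end{document}
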